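\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\Exc}{\textup{\textsf{Exc}}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Frob}{Frob}
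\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Exceptional isogenies on Shimura curves]{Exceptional isogenies on Shimura curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x$ and $y$ be algebraic points of a projective Shimura curve attached to a quaternion algebra over an arbitrary totally real field. We prove that $y$ is congruent to a Hecke translate of $x$ modulo infinitely many primes, and that there are $\gg \log t/\log\log t$ such primes of norm at most $t$. This builds on work of Charles, Shankar--Tang, and Shankar--Shankar--Tang--Tayou. As an application, any two Jacobians of curves $v^5=u(u-1)(u-a)$ over a number field have geometrically isogenous reductions at this many primes, and so do any two members of one of Mumford's families of abelian fourfolds. The results are unconditional.
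\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field, and $B$ a quaternion algebra over $F$ which is split at exactly one real place. Write $\hB=B\otimes\widehat{\ZZ}$ and $\HH^\pm=\C\setminus\R$. Each compact open subgroup $U\subset\hB^\times$ gives a Shimura curve $M_U$ over $F$, with complex points $B^\times\backslash\HH^\pm\times\hB^\times/U$. The group $\hB^\times$ acts on the right on $M=\varprojlim M_U$. The \textbf{Hecke orbit} of $x\in M_U(\overline F)$ is the image in $M_U$ of $\tx\hB^\times$, for any lift $\tx$ of $x$ to $M$.

\begin{definition}
Let $K/F$ be a finite extension, let $x,y\in M_U(K)$, and fix an integral model of $M_U$. A prime $w$ of $K$ is \textbf{exceptional for $(x,y)$} if some point in the Hecke orbit of $x$ has the same reduction as $y$ at a place of $\overline K$ above $w$. We write $\Exc(x,y;t)$ for the set of exceptional primes of norm at most $t$.
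\end{definition}

A change of model affects only finitely many primes.

The classical case is $B=M_2(\Q)$. Here $x$ and $y$ are elliptic curves, and a prime is exceptional when their reductions are geometrically isogenous. Such primes usually have density zero. Nevertheless, by comparing the growth of heights along a Hecke orbit with local intersection numbers, Charles showed that they never run out.

\begin{theorem}[Charles \cite{Cha}]
Two elliptic curves over a number field have geometrically isogenous reductions at infinitely many primes.
\end{theorem}

A quantitative version appeared very recently.

\begin{theorem}[David, Fu and Wang, Theorem 1.1 in \cite{DFW}]
For two elliptic curves over a number field and any $0<\eta<1/2$, the number of such primes of norm at most $t$ is $\gg(\log\log t)^\eta$.
\end{theorem}

Charles's method was extended to Hilbert modular surfaces by Shankar and Tang \cite{ST}, and to Shimura varieties attached to quadratic spaces over $\Q$ by Shankar, Shankar, Tang and Tayou \cite{SSTT} and Tayou \cite{Tay}. When $F=\Q$, the surface $M_U\times M_U$ is of this last type. When $F\neq\Q$ it is not, and to our knowledge even the infinitude of the exceptional primes has not appeared in the literature. We prove it for every $F$, with a lower bound of logarithmic size.

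\begin{theorem}\label{thm:main}
Suppose that $B$ is a division algebra, as is automatic when $F\neq\Q$. For every finite extension $K/F$ and all $x,y\in M_U(K)$ there is a constant $c>0$ such that, for all sufficiently large $t$,
\[ \#\Exc(x,y;t)\geq c\,\frac{\log t}{\log\log t}. \]
\end{theorem}

The theorem applies to the usual families of abelian varieties over these curves.

\begin{corollary}\label{cor:examples}
Let $A$ and $A'$ be abelian varieties over a number field which are either
\begin{enumerate}
\item the Jacobians of the genus $4$ curves $v^5=u(u-1)(u-a)$ and $v^5=u(u-1)(u-a')$, with $a,a'\neq0,1$; or
\item two members of the same connected family of abelian fourfolds of Mumford type.
\end{enumerate}
Then $A$ and $A'$ have geometrically isogenous reductions at $\gg\log t/\log\log t$ primes of norm at most $t$.
\end{corollary}

One expects the true count to grow like a power of $t$, and we do not come close to this. We use the Hecke correspondences of degree about $X$. There are about $X$ of them, and each contributes an arithmetic intersection number of size $X\log X$. Theorem~\ref{thm:main} says that, up to a constant factor, each of them supplies a new prime. A better bound from these correspondences would have to show that the intersection numbers typically involve an unbounded number of primes.

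The global strategy is that of Charles. From \cite{SSTT} we take the ideas of summing over many degrees, of counting close Hecke translates as vectors in a lattice, and of using the global height to control the shortest such vector. That very close translates lie in a plane is an idea found in \cite{Cha}, \cite{ST} and \cite{DFW}. Our task is to obtain local estimates over $F$ which are uniform in the place and lose essentially nothing. To do so we saturate that plane, and transfer the closeness to one of its short vectors. When the shortest vector has norm divisible by the prime in question, we show that the resulting loss is negligible on average over the primes. In particular we never need an intersection formula for isogenies of degree divisible by that prime.

Section~\ref{sec:recap} collects the facts about Shimura curves that we use. Section~\ref{sec:sparse} reduces the theorem to the case in which exceptional primes are sparse. The global estimates are in Section~\ref{sec:heights}, and the local ones in Sections~\ref{sec:lattices} and~\ref{sec:local}. They are combined in Section~\ref{sec:assembly} to prove Theorem~\ref{thm:main}, and Corollary~\ref{cor:examples} is deduced in Section~\ref{sec:av}.

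\medskip
\emph{A question.} Our argument does not distinguish large supersingular primes from ordinary ones. If neither $x$ nor $y$ is a CM point, are infinitely many exceptional primes ordinary?

\section{Recap on Shimura curves}\label{sec:recap}

From now on $B$ is a division algebra, so that $M_U$ is projective. Put $d=[F:\Q]$ and fix a maximal order $\cO\subset B$.

To prove Theorem~\ref{thm:main} we may shrink $U$, enlarge $K$, and replace $x$ and $y$ by lifts. We therefore assume that $K/F$ is Galois and that $U=(1+N\hO)^\times$. Here $N$ is a positive integer divisible by every prime at which $B$ ramifies, and by $l^2l'^2$, for two distinct odd primes $l,l'$ above which $B$ is unramified. We fix a prime $\fl\mid l$ of $F$ and a lift $\tx\in M(\overline K)$ of $x$. We use the same notation for a point $\tx g$ and for its images at finite level. If $y$ lies in the Hecke orbit of $x$ then every prime is exceptional, so \emph{we assume that it does not}.

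Let $S$ be a finite set of primes of $F$ which generates the narrow class group, and contains all primes dividing $2N$ or the absolute discriminant of $K$. A place $w$ of $K$ is \textbf{good} if it is finite and does not lie above $S$, and \textbf{bad} otherwise. For each $w$ we fix an embedding of $\overline K$ in the completed algebraic closure $\C_w$ of $K_w$, whose absolute value $|\cdot|_w$ extends the usual one on $\Q$. For finite $w$, the prime of $F$ below $w$ is always called $\fp$.

Implied constants may depend on all the data fixed so far. They never depend on a good place $w$. As there are finitely many bad places, they need not depend on a bad place either.

For a prime $\fp$ of $F$ write $U=U_\fp U^\fp$ and $U^{[\fp]}=\cO_\fp^\times U^\fp$. Thus $U^{[\fp]}=U$ if $\fp\nmid N$. A superscript $\fp$ means that the component at $\fp$ is omitted. The following facts are in \cite{DN} for (1), \cite[\S\S6, 9--11]{Car} and \cite{Jar} for (2)--(5), and \cite{BZ}, \cite{Var} for (6) and the ramified case of (2). See also \cite[\S4]{YZ} and \cite[Chapters 3 and 8]{YZZ}.

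\begin{theorem}[Doi--Naganuma, Carayol, \v{C}erednik--Drinfeld]\label{thm:facts}
Let $\fp$ be a prime of $F$, of norm $q$.
\begin{enumerate}
\item For each real place $\tau$ of $F$, let $V$ be the quaternion algebra with $\widehat V\cong\hB$ which is split at $\tau$ and at no other real place. Then, compatibly with the Hecke action,
\[ M_{U,\tau}(\C)=V^\times\backslash\HH^\pm\times\hB^\times/U. \]
The geometric components of $M_U$ have genus at least $2$. They form a torsor under $F_+^\times\backslash\widehat F^\times/\Nrd(U)$, on which $\hB^\times$ acts through the reduced norm.
\item For $H\subset U^\fp$ open, the curves $M_{\cO_\fp^\times H}$ have proper semistable models at $\fp$, which are smooth if $B$ is split at $\fp$. The transition maps are finite \'etale, and $\hB^{\fp\times}$ acts on the limit $\cM_\fp$. Only central elements of $U^\fp$ fix a geometric point of $\cM_\fp$. The map $M\to M_{U^{[\fp]}}$ is pro-\'etale.
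\item If $B$ is split at $\fp$, then $\cM_\fp$ carries a $\hB^{\fp\times}$-equivariant divisible $O_{F,\fp}$-module $\cG$ of dimension $1$ and height $2$. The completion of $\cM_\fp$ at a geometric closed point $\bar z$ is the universal deformation space of $\cG_{\bar z}$.
\item If $B$ is split at $\fp$, the translates of a point $z$ by elements of $\cO_\fp$ with reduced norm a uniformiser correspond to the submodules $C\subset\cG_z$ of order $q$, and carry the modules $\cG_z/C$. If $C$ reduces to the kernel of Frobenius, the translate reduces to $\Frob(\bar z)$, up to the action of the centre.

For $\fp\nmid N$, the resulting correspondence $T_\fp$ on $M_U$ has a regular model at $\fp$, with finite flat projections $\pi_1,\pi_2$ of degree $q+1$. Its special fibre is $C_1+C_2$, where $\pi_i$ is an isomorphism on $C_i$ and has degree $q$ on $C_{3-i}$. The curves $C_1$ and $C_2$ cross transversally at the supersingular points, and every geometric component contains such a point.
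\item If $B$ is split at $\fp$, the points of $M_{\cO_\fp^\times H}$ with supersingular reduction are, compatibly with the Hecke action,
\begin{equation}\label{eq:unif}
V^\times\backslash\cD\times\ZZ\times\hB^{\fp\times}/H.
\end{equation}
Here $V$ is the totally definite quaternion algebra with $\widehat V^\fp\cong\hB^\fp$, which acts on $\ZZ$ through $\ord_\fp\circ\Nrd$, and $\cD$ is the Lubin--Tate disc. On the special fibre, Frobenius translates $\ZZ$ by $\pm1$.
\item If $B$ is ramified at $\fp$, then all of $M_{\cO_\fp^\times H}$ is given by \eqref{eq:unif}, with $V$ defined in the same way and $\cD=\PP^1\setminus\PP^1(F_\fp)$.
\end{enumerate}
\end{theorem}

The action on the Lubin--Tate disc is made linear by the period map.

\begin{theorem}[Gross and Hopkins, \S23 in \cite{GH}]\label{thm:GH}
In the situation of Theorem~\ref{thm:facts}(5), let $R$ be the maximal order of $V_\fp$ and $\varpi$ a uniformiser of $F_\fp$. There is an \'etale map $\Phi:\cD\to\PP^1$ which is $R^\times$-equivariant, for a representation of $R$ by $2\times2$ matrices with integral entries. It maps the closed disc of radius $|\varpi|^{1/2}$ about the origin isomorphically onto the disc of the same radius, and is therefore an isometry there.
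\end{theorem}

A point of $M$ whose stabiliser in $\hB^\times$ is not central is a \textbf{CM point}. By complex uniformisation, the stabiliser is $\iota(L^\times)\overline{F^\times}$, for a CM quadratic extension $L/F$ and an embedding $\iota:L\to\hB$. For a suitable $F$-embedding $L\subset\overline F$, the element $\iota(\alpha)$ acts on the tangent line by $\bar\alpha/\alpha$. By the Skolem--Noether theorem, the CM points with a given field $L$ form a single $\hB^\times$-orbit.

At an ordinary point $\bar z$ of $\cM_\fp$, the deformation space in Theorem~\ref{thm:facts}(3) is a Lubin--Tate formal $O_{F,\fp}$-module of height $1$. Automorphisms of $\cG_{\bar z}$ act on it through multiplication by $O_{F,\fp}^\times$. Its origin, where $\cG$ is the product of its connected and \'etale parts, is the \textbf{canonical lift} of $\bar z$.

\begin{lemma}\label{lem:canonical}
Let $\bar z$ be an ordinary point of $\cM_\fp$, and suppose that $\Frob^f(\bar z)=\bar zu$ with $f\geq1$ and $u\in U^\fp$. Then any point $z_0$ of $M$ above the canonical lift of $\bar z$ is a CM point. If $L$ is its field, then $u\equiv\iota(\pi)^\fp$ modulo the centre, for some $\pi\in L\setminus F$.
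\end{lemma}

\begin{proof}
Divide $\cG_{z_0}$ by the connected part of $\cG_{z_0}[\fp^f]$. By Theorem~\ref{thm:facts}(4) this gives a translate $z_0g_\fp$, where $g_\fp\notin F_\fp^\times\cO_\fp^\times$. This translate is again a canonical lift, and it reduces to $\bar zu$ up to the centre. Hence $z_0g_\fp=z_0uk\zeta$ with $k\in\cO_\fp^\times$ and $\zeta$ central. The element $uk\zeta g_\fp^{-1}$ fixes $z_0$, and its component at $\fp$ is not central. It is therefore $\iota(\pi)$ modulo the centre, with $\pi\notin F$.
\end{proof}

Every ordinary point satisfies the hypothesis for some $f$ and $u$.

\section{Sparsity of exceptional primes}\label{sec:sparse}

For $\sigma\in\Gal(\overline K/K)$ write $\sigma\tx=\tx u(\sigma)$ with $u(\sigma)\in U$. The component of $u(\sigma)$ at $\fl$ defines a representation
\[ \rho_x:\Gal(\overline K/K)\longrightarrow\PGL_2(F_\fl), \]
unramified at the good places. For good $w$, let $r_x(w)$ be the ratio of the eigenvalues of $\rho_x(\Frob_w)$, defined up to inversion. Define $\rho_y$ and $r_y(w)$ in the same way. These ratios are congruent to $1$ modulo $l^2$, so two of them whose quotient is a root of unity are equal.

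\begin{lemma}\label{lem:frob}
A good place $w$ is exceptional if and only if $r_x(w)=r_y(w)^{\pm1}$.
\end{lemma}

\begin{proof}
Suppose that $z$ is in the Hecke orbit of $x$ and has the same reduction as $y$. The representations $\rho_z$ and $\rho_x$ are conjugate on an open subgroup of $\Gal(\overline K/K)$. Since the tower $\cM_\fp$ is \'etale, $\rho_z$ and $\rho_y$ take conjugate values on a power of $\Frob_w$. So $r_x(w)^m=r_y(w)^{\pm m}$ for some $m\geq1$, and the equality follows.

For the converse, suppose first that $x$ is supersingular at $w$. By Theorem~\ref{thm:facts}(5), a power of Frobenius acts on the supersingular points of $\cM_\fp$ as a central element of $U^\fp$. Thus $r_x(w)=1$. If $x$ is ordinary, Lemma~\ref{lem:canonical} gives $r_x(w)=(\pi/\bar\pi)^{\pm1}\neq1$. This number is not $-1$ either, so it generates the CM field of the canonical lift over $F$.

Hence if $r_x(w)=r_y(w)^{\pm1}$, then either both reductions are supersingular, or both are ordinary and their canonical lifts have the same CM field. The supersingular points form one prime-to-$\fp$ Hecke orbit, by \eqref{eq:unif}, and CM points with the same field are Hecke translates of one another. In both cases the reduction of $y$ lies in the image of the reduction of $x$ under a Hecke correspondence. These correspondences are composites of finite flat correspondences on the smooth model, so $w$ is exceptional.
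\end{proof}

Let $P$ be the set of primes of $F$ lying below a good exceptional place.

\begin{proposition}\label{prop:sparse}
Either $P$ contains a set of positive density, or $\sum_{\fp\in P}1/\Nm\fp$ converges.
\end{proposition}

\begin{proof}
Let $G$ be the Galois group over $F$ of the Galois closure of the field cut out by $\rho_x$ and $\rho_y$ over $K$. It is a compact $l$-adic Lie group, unramified outside $S$. Put $n=[K:F]$ and $\theta=\mathrm{tr}^2/\det$. Let $C$ be the set of $\gamma\in G$ such that
\[ \theta\bigl(\rho_x(s\gamma^ns^{-1})\bigr)=\theta\bigl(\rho_y(s\gamma^ns^{-1})\bigr)\quad\text{for some }s\in G. \]
The condition depends only on the image of $s$ in $\Gal(K/F)$, so $C$ is a closed analytic subset of $G$, stable under conjugation. By Lemma~\ref{lem:frob}, a prime $\fp\notin S$ lies in $P$ exactly when $\Frob_\fp\in C$.

If $C$ has non-empty interior, the Chebotarev Density Theorem gives the first alternative. Otherwise $C$ is empty or has smaller dimension than $G$. For such a set Serre \cite[Th\'eor\`emes 8 and 10]{Ser} showed that $\Frob_\fp\in C$ for only $O(t/(\log t)^{1+c})$ primes of norm at most $t$, for some $c>0$. Partial summation gives the second alternative.
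\end{proof}

In the first case $\#\Exc(x,y;t)\gg t^{1/[K:F]}/\log t$, and Theorem~\ref{thm:main} holds. \emph{We assume from now on that $\sum_{\fp\in P}1/\Nm\fp<\infty$.}

\section{Heights along a Hecke orbit}\label{sec:heights}

Put $\Delta=\hO\cap\hB^\times$. For $g\in\Delta$ let $\fn(g)$ be the ideal of $O_F$ generated by $\Nrd(g)$, and define
\[ \deg g=\Nm\fn(g),\qquad \varrho(g)=\prod_{\fp\mid\fn(g)}\Bigl(1+\frac1{\Nm\fp}\Bigr),\qquad T_gx=\sum_{g'U\subset UgU}[\tx g']. \]
Then $T_gx$ is a $K$-rational divisor on $M_U$ of degree $O(\varrho(g)\deg g)$. The number of double cosets $UgU$ with $\fn(g)=\fn$ is at most a constant times the number of square divisors of $\fn$. The usual estimates for multiplicative functions therefore give, for $X\geq 16$,
\begin{equation}\label{eq:rho}
\max_{\deg g\leq X}\varrho(g)\ll\log\log X,\qquad \sum_{UgU:\ \deg g\leq X}\varrho(g)^2\ll X.
\end{equation}
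If $\fn$ is squarefree and prime to $N$, the $g\in\Delta$ with $\fn(g)=\fn$ and $g_\fp\in U_\fp$ for all $\fp\mid N$ form one double coset. Its correspondence is $T_\fn=\prod_{\fp\mid\fn}T_\fp$, of degree $\psi(\fn)=\prod_{\fp\mid\fn}(\Nm\fp+1)$.

We metrise the canonical bundle $\omega$ of $M_U$ as follows. At the infinite places we take the Poincar\'e metric. At a prime $\fp$ we pull back the metric defined by the dualising sheaf of the model of $M_{U^{[\fp]}}$. Let $h$ be the resulting absolute height, extended additively to divisors. The formula for $h(T_\fp z)$ below is due to Autissier \cite{Aut} for modular curves and to Zhang \cite{Zha} for Shimura curves. We include a proof because we also need the pointwise bound.

\begin{lemma}\label{lem:height}
Let $\fp\nmid N$ have norm $q$, and let $z\in M_U(\overline F)$. Then
\[ h(T_\fp z)=(q+1)h(z)+(q-1)\frac{\log q}{d}, \]
and $|h(z')-h(z)|\leq(\log q)/d$ for every point $z'$ of $T_\fp z$.
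\end{lemma}

\begin{proof}
On the generic fibre the projections of $T_\fp$ are \'etale, so $\pi_1^*\omega=\pi_2^*\omega$. By Theorem~\ref{thm:facts}(1) and (2), this identification is an isometry at every place other than $\fp$.

Let $\omega_0$ be the dualising sheaf of the model of $T_\fp$ at $\fp$. As $\pi_1$ is \'etale at the generic points of $C_1$, we have $\omega_0=\pi_1^*\omega(E)$ with $E$ supported on $C_2$. On a component of $C_1$, the degree of $\omega_0$ exceeds that of $\pi_1^*\omega$ by the number of nodes, which is its intersection number with $C_2$. Hence $E=C_2$. By symmetry $\omega_0=\pi_2^*\omega(C_1)$, and so
\[ \pi_2^*\omega=\pi_1^*\omega(C_2-C_1). \]
The pointwise bound holds because $C_1+C_2$ is the fibre. The formula holds because $\pi_{1*}(C_2-C_1)$ is $q-1$ times the fibre.
\end{proof}

For each place $w$ of $K$ we choose a non-negative Weil function $\lambda_w$ for the divisor $y$ on $M_U(\C_w)$. At a good place we take the one given by the smooth model. Thus $\lambda_w(z)$ is minus the logarithm of the distance from $z$ to $y$ if the two points lie in one residue disc, and is $0$ otherwise.

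By Theorem~\ref{thm:facts}(1), the squarefree ideals $\fn$ prime to $N$ for which $T_\fn x$ lies on the component of $y$ are those in a certain non-empty union of narrow ray classes. For a constant $A$, let $\cN(X)$ be the set of such $\fn$ which are prime to $S\cup P$ and satisfy
\[ X/2<\Nm\fn\leq X,\qquad \psi(\fn)\leq AX. \]
Ideals are equidistributed in ray classes, and $\sum_{\fp\in P}1/\Nm\fp$ converges. So the sieve of Eratosthenes gives $\gg X$ ideals satisfying all the conditions but the last. Since $\sum_{\Nm\fn\leq X}\psi(\fn)\ll X^2$, the last condition removes $O(X/A)$ of them. We fix $A$ so large that $\#\cN(X)\gg X$ for large $X$, and put
\[ I_w(X)=\sum_{\fn\in\cN(X)}\lambda_w(T_\fn x). \]

\begin{proposition}\label{prop:global}
For every $g\in\Delta$ and all large $X$,
\begin{align}
\sum_w\lambda_w(T_gx)&\ll\varrho(g)\deg g\cdot\log(2\deg g),\label{eq:upper}\\
\sum_wI_w(X)&\gg X^2\log X.\label{eq:lower}
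\end{align}
In particular $\sum_w\lambda_w(T_\fn x)\ll X\log X$ for $\fn\in\cN(X)$.
\end{proposition}

\begin{proof}
Let $h_y$ be the Weil height defined by the $\lambda_w$. The divisor $T_gx$ is $K$-rational and avoids $y$, so $\sum_w\lambda_w(T_gx)\asymp h_y(T_gx)$. Since $\omega$ is ample, $h_y\ll1+|h|$. On the component of $y$ the divisor $y$ is also ample, so there $h_y\geq ch-O(1)$ for some $c>0$.

Write $g$ as the product of an element of $\hO^\times$ and of elements of the rings $\cO_\fp$ whose reduced norms are uniformisers. A factor at $\fp\nmid N$ changes $h$ by at most $\log\Nm\fp$, by Lemma~\ref{lem:height}. The remaining factors lie in finitely many double cosets. Each of these is an \'etale correspondence on the generic fibre, so it preserves $\omega$ and changes $h$ by $O(1)$. Hence every point of $T_gx$ has height $O(\log(2\deg g))$, which gives \eqref{eq:upper}.

By Lemma~\ref{lem:height} again, the mean of $h$ over $T_\fn x$ is at least $h(x)+(\log\Nm\fn)/3d$. Summing over $\fn\in\cN(X)$ gives \eqref{eq:lower}.
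\end{proof}

\section{Close translates as lattice vectors}\label{sec:lattices}

We now describe the Hecke translates of $x$ which lie near $y$ at a given place $w$. Given $c_w\geq0$, we call a coset $gU$ \textbf{close at $w$} if $g\in\Delta$ and $\lambda_w(\tx g)>c_w$, and if moreover $g_\fp\in U_\fp$ when $w$ is finite.

\begin{proposition}\label{prop:lattice}
There are constants $c_w\geq0$, equal to $0$ for good $w$, with the following property. Suppose that some coset is close at $w$. Then there exist
\begin{itemize}
\item an anisotropic quadratic space $(V,Q)$ over $F$, of dimension $2$ or $4$;
\item an $O_F$-lattice $\Lambda\subset V$ with $Q(\Lambda)\subset O_F$, and an ideal $\fc\subset O_F$;
\item a Euclidean norm $\|\cdot\|$ on $V\otimes_\Q\R$, and an $F$-linear map $\ell:V\to\C_w$;
\item a set of \textbf{admissible} vectors in $\Lambda\setminus\{0\}$,
\end{itemize}
such that the following hold, where
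\[ \size(\alpha)=\|\alpha\|^{2d},\qquad \delta(\alpha)=-\log\bigl(|\ell(\alpha)|_w\,|Q(\alpha)|_w^{-1/2}\bigr). \]
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every real place $\tau$ we have $|\tau Q(\alpha)|\leq\|\alpha\|^2$. For $a\in F$ we have $\|a\alpha\|\leq\max_\tau|\tau a|\cdot\|\alpha\|$.
\item There is an injection $gU\mapsto\alpha$ from close cosets to admissible vectors, with
\[ Q(\alpha)O_F=\fc\,\fn(g),\qquad\size(\alpha)\ll\deg g,\qquad\lambda_w(\tx g)\leq\delta(\alpha)+O(1). \]
\item For every admissible $\alpha$ there is $g\in\Delta$ with $\deg g\leq\size(\alpha)$ and $\delta(\alpha)\leq\lambda_w(\tx g)+O(1)$.
\item If $w$ is infinite, every non-zero $\alpha\in\Lambda$ is admissible. If $w$ is good, $\alpha\in\Lambda$ is admissible if and only if $Q(\alpha)\notin\fp$. If $w$ is finite and bad, there is an integer $m_w\geq1$ such that every vector congruent modulo $m_w\Lambda$ to one in the image of \textup{(ii)} is admissible.
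\item If $\dim V=4$, then $\ell\neq0$ and $Q=\ell_1\ell_2-\ell_3\ell$ for $F$-linear maps $\ell_i:V\to\C_w$. All four maps have absolute value $O(\|\alpha\|)$ at $\alpha\in\Lambda$. If $w$ is also good, the bilinear form of $Q$ has rank $2$ on $\Lambda/\fp\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
For finite $w$ we work at the level $U'=U^{[\fp]}$, and adelic relations are understood away from $\fp$. For infinite $w$ we put $U'=U$.

\emph{Uniformisation.} Suppose first that $w$ is infinite, or that $B$ is ramified at $\fp$, or that $y$ is supersingular at $w$. Let $V$ and $\cD$ be as in part (1), (6) or (5) of Theorem~\ref{thm:facts}, where $\cD=\HH^\pm$ in the first case. Note that $V$ is a division algebra. Write $y=[\eta,0,a]$ and $\phi(\zeta)=[\zeta,0,a]$, omitting the middle coordinate if $w$ is infinite. Put $\iota(\alpha)=a^{-1}\alpha a$. Let $V^0$ be $V^\times$ if $w$ is infinite, and the group of elements whose reduced norm is a unit at $\fp$ otherwise. Let $\Phi:\cD\to\PP^1$ be the inclusion or the period map.

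In the remaining case $y$ is ordinary. Let $\cD$ be the residue disc of a lift $\eta$ of $y$ to $\cM_\fp$, and let $\phi$ be its projection to $M_{U'}$. By Lemma~\ref{lem:canonical}, the origin of $\cD$ lifts to a CM point, with a field $V=L$ and an embedding $\iota$. Let $R=\iota_\fp^{-1}(\cO_\fp)$ and $V^0=L^\times\cap R^\times$. An element of $\hB^{\fp\times}$ fixes the reduction of $\eta$ if and only if it fixes the canonical lift. Modulo $U^\fp$, these elements are therefore the $\iota(\alpha)$ with $\alpha\in V^0$. Such an element acts on the formal module $\cD$ by a scalar, and the action on the tangent line shows that this scalar is $\bar\alpha/\alpha$. We denote this action by $\zeta\mapsto\alpha^{-1}\zeta$, and let $\Phi$ be the logarithm of the formal module.

If $w$ is good, put $c_w=0$. If $w$ is bad, choose a small closed disc $\cD_0$ about $\eta$ on which $\phi$ and $\Phi$ are bi-Lipschitz. Then take $c_w$ so large that every close translate lies in $\phi(\cD_0)$.

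Fix a close coset $g_1U$. For a suitable representative $g_1$, the point $\tx g_1$ is given at infinite level by a point $\xi\in\cD$. In all four cases we then have the following description, for any $g$ whose component at $\fp$ (if there is one) lies in $\cO_\fp^\times$:
\begin{equation}\label{eq:fibre}
\phi^{-1}(\tx g)=\{\alpha^{-1}\xi:\ \alpha\in V^0,\ g\in g_1\iota(\alpha)U'\}.
\end{equation}

\emph{The lattice and the forms.} Let $\Lambda$ consist of those $\alpha\in V$ for which $g_1\iota(\alpha)$ lies in $\hO$, and which for finite $w$ also lie in the following lattice $\Lambda_\fp\subset V_\fp$. In the ordinary and supersingular cases $\Lambda_\fp$ is the order $R$. If $B$ is ramified at $\fp$, the $\alpha\in V_\fp^\times$ of unit norm with $\alpha^{-1}\xi\in\cD_0$ form a compact set, and $\Lambda_\fp$ is any lattice containing it.

Choose a totally positive $\kappa\in F$ such that $\fc=\kappa\,\fn(g_1)^{-1}$ belongs to a fixed finite set of integral ideals supported on $S$. Let $Q$ be $\kappa$ times the norm form of $V$. Then $Q(\Lambda)\subset\fc$, and $\kappa$ is a unit at $\fp$ if $w$ is good.

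Put $\|\alpha\|^2=\sum_\tau\|\alpha\|_\tau^2$, where $\|\alpha\|_\tau^2=\tau Q(\alpha)$ whenever this form is definite. The only other case is the real place below an infinite $w$. There we take any Euclidean norm on $V\otimes_\tau\R$ with $\|\alpha\|_\tau^2\geq|\tau Q(\alpha)|$. This gives (i). It also shows that
\begin{equation}\label{eq:size}
1\leq|\Nm Q(\alpha)|\leq\size(\alpha)\qquad\text{for }0\neq\alpha\in\Lambda.
\end{equation}

In the ordinary case put $\ell(\alpha)=\bar\alpha\Phi(\xi)-\alpha\Phi(\eta)$. Otherwise put $\ell(\alpha)=\det(\alpha v_\eta,v_\xi)$, where $v_\eta,v_\xi\in\C_w^2$ are vectors of norm one representing $\Phi(\eta)$ and $\Phi(\xi)$. Complete each of them to an orthonormal basis of determinant one. In these bases $\ell$ is, up to sign, a matrix entry of $\alpha$, and $Q=\kappa\det$. This proves the first part of (v). The last part holds because $R$ is the maximal order of a local division algebra.

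\emph{Distances.} If $w$ is good, then $\xi$ and $\eta$ are defined over the completion of an unramified extension of $\Q_p$, where $p$ is odd. They therefore lie in a disc stable under $V^0$ on which $\Phi$ is an isometry. Hence the distance from $\alpha^{-1}\xi$ to $\eta$ is exactly $|\ell(\alpha)|_w$ for $\alpha\in V^0$. We declare $\Lambda\cap V^0$ to be the admissible set.

If $w$ is infinite, then
\[ \frac{|\alpha^{-1}\xi-\eta|^2}{|\mathrm{Im}(\alpha^{-1}\xi)\,\mathrm{Im}(\eta)|}=\mathrm{const}\cdot e^{-2\delta(\alpha)}. \]
The left side is $4\sinh^2(r/2)$ for two points of one half-plane at hyperbolic distance $r$, and is at least $4$ for points of opposite half-planes. We declare all non-zero vectors admissible.

If $w$ is finite and bad, we call $\alpha\in\Lambda\cap V^0$ admissible when $\alpha^{-1}\xi\in\cD_0$. These conditions define a compact open subset of $V_\fp^\times$, which gives (iv). On that subset the distance from $\alpha^{-1}\xi$ to $\eta$ is $\asymp|\ell(\alpha)|_w$.

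\emph{Proof of \textup{(ii)} and \textup{(iii)}.} Given a close coset $gU$, choose $\alpha$ as in \eqref{eq:fibre}, with $\alpha^{-1}\xi\in\cD_0$ if $w$ is bad. Then $\alpha$ is admissible, it determines $gU$, and $Q(\alpha)O_F=\fc\,\fn(g)$. The distance formulae give $\lambda_w(\tx g)\leq\delta(\alpha)+O(1)$. We also have $\|\alpha\|_\tau^2\ll|\tau Q(\alpha)|$ for all $\tau$; at the indefinite place this is because $\cD_0$ is compact. Multiplying $\alpha$ by a unit in $O_F^\times\cap U$ changes none of this. By Dirichlet's unit theorem we may thus arrange that all the $|\tau Q(\alpha)|$ are comparable, and then $\size(\alpha)\ll\deg g$.

Conversely, given an admissible $\alpha$, put $g=g_1\iota(\alpha)$, with component $1$ at $\fp$ if $w$ is finite. Then $g\in\Delta$, and $\deg g\leq\size(\alpha)$ by \eqref{eq:size}. At level $U'$ the point $\tx g$ is within $O(e^{-\delta(\alpha)})$ of $y$. If $U'\neq U$, the map $M_U\to M_{U'}$ is a fixed \'etale Galois cover. After multiplying $g$ by an element of $\cO_\fp^\times$, the same estimate therefore holds at level $U$.
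\end{proof}

\section{Bounding the contribution of one place}\label{sec:local}

Let $X$ be large. If $w$ is good and not exceptional, then $I_w(X)=0$. For every other finite place, $\fp$ lies in $S\cup P$ and so divides no ideal in $\cN(X)$. Hence every term of $I_w(X)$ which exceeds $c_w$ comes from a close coset. Proposition~\ref{prop:lattice}(ii) attaches to it a vector of size $O(X)$. The total number of terms is $O(X^2)$.

We use two standard facts about a Euclidean lattice of bounded rank with successive minima $\mu_1\leq\mu_2\leq\cdots$. It has a basis whose lengths are $O(\mu_i)$, and it has $O(\prod_i\max(1,r/\mu_i))$ points in the ball of radius $r$. For the lattices of Proposition~\ref{prop:lattice} we have $\mu_1\geq1$, by \eqref{eq:size}.

Write $(\alpha,\beta)$ for the bilinear form of $Q$. Since $Q$ is anisotropic, the Gram determinant $\Gamma$ of any $F$-independent vectors of $\Lambda$ is a non-zero element of $O_F$. If the vectors have size $O(X)$, then all conjugates of $\Gamma$ are at most $X^{O(1)}$ in absolute value. By the product formula,
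\begin{equation}\label{eq:gram}
X^{-O(1)}\leq|\Gamma|_w\leq X^{O(1)}.
\end{equation}

\subsection*{The number of close translates}

\begin{lemma}\label{lem:count}
\leavevmode
\begin{enumerate}
\item If $w$ is good, then $I_w(X)$ has $O(X+X^2/\Nm\fp)$ non-zero terms.
\item For any fixed $w$ and $\varepsilon>0$ there is a constant $D$ such that, for large $X$, at most $\varepsilon X^2$ terms of $I_w(X)$ exceed $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We count vectors of $\Lambda$ in a ball of radius $r\asymp X^{1/2d}$. If $\dim V=2$ there are $O(X)$ of them, and both claims hold. So let $\dim V=4$.For (1), put $\nu_i=\mu_{(i-1)d+1}$. There are $F$-independent vectors $\beta_1,\dots,\beta_4\in\Lambda$ with $\|\beta_i\|\leq\nu_i$. By Proposition~\ref{prop:lattice}(v), the Gram determinant of $\beta_1,\dots,\beta_j$ lies in $\fp^{j-2}$ for $j=3,4$. Taking norms gives $(\nu_1\cdots\nu_j)^{2d}\gg\Nm\fp^{j-2}$. The number of vectors is therefore
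\[ \ll\max_{0\leq j\leq4}\frac{X^{j/2}}{(\nu_1\cdots\nu_j)^d}\ll X+\frac{X^{3/2}}{\Nm\fp^{1/2}}+\frac{X^2}{\Nm\fp}\ll X+\frac{X^2}{\Nm\fp}. \]

For (2), suppose first that $w$ is finite. The vectors in question lie in a sublattice defined by $|\ell(\alpha)|_w\ll e^{-D}$. Its index is finite, and tends to infinity with $D$ because $\ell\neq0$. If $w$ is infinite, they lie in the slab $|\ell(\alpha)|_w\ll e^{-D}r$, which occupies a proportion of the ball tending to $0$ as $D\to\infty$. For fixed $D$ and $X\to\infty$, the count is in both cases asymptotic to volume divided by covolume.
\end{proof}

\subsection*{Very close translates}

\begin{lemma}\label{lem:plane}
There is a constant $C_0$, independent of $w$, with the following properties. Call a term of $I_w(X)$ \textbf{deep} if it exceeds $C_0\log X$.
\begin{enumerate}
\item The vectors attached to the deep terms span an $F$-space of dimension at most $2$.
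\item Let $\alpha_1,\alpha_2,\alpha\in\Lambda\setminus\{0\}$ have size $O(X)$. If $\alpha_1,\alpha_2$ are $F$-independent and $\alpha\in F\alpha_1+F\alpha_2$, then
\[ \delta(\alpha)\geq\min(\delta(\alpha_1),\delta(\alpha_2))-O(\log X). \]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:gram} we have $\delta(\alpha)=-\log|\ell(\alpha)|_w+O(\log X)$ for all the vectors concerned.

For (1) we may assume that $\dim V=4$. By Proposition~\ref{prop:lattice}(v),
\[ (\alpha,\beta)=\ell_1(\alpha)\ell_2(\beta)+\ell_2(\alpha)\ell_1(\beta)-\ell_3(\alpha)\ell(\beta)-\ell(\alpha)\ell_3(\beta). \]
The first two terms contribute a matrix of rank at most $2$ to any Gram matrix. So the Gram determinant of three deep vectors has absolute value at most $X^{O(1)-C_0}$ at $w$. If $C_0$ is large, \eqref{eq:gram} forces the three vectors to be dependent.

For (2), write $\alpha=a_1\alpha_1+a_2\alpha_2$. Pair this equation with $\alpha_1$ and $\alpha_2$, and solve by Cramer's rule. By \eqref{eq:gram} we obtain $|a_i|_w\leq X^{O(1)}$. Now apply $\ell$.
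\end{proof}

Let $J_w(X)$ be the sum of the deep terms of $I_w(X)$. The next proposition is the main local estimate.

\begin{proposition}\label{prop:deep}
For every place $w$ we have $J_w(X)\ll X^{3/2}(\log X)^2$. If $w$ is good, then moreover one of the following holds.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item There is $g_w\in\Delta$ with $\deg g_w\ll X$ such that
\[ J_w(X)\ll X\log X+X\,\frac{\lambda_w(T_{g_w}x)}{\deg g_w}. \]
\item We have $\Nm\fp\ll X$ and
\[ J_w(X)\ll X\log X+\frac{X^{3/2}\log X\log\log X}{\Nm\fp^{1/2}}. \]
\end{enumerate}
\end{proposition}

\begin{proof}
If $J_w(X)\ll X\log X$, then (I) holds with $g_w=1$. We may therefore assume that there is a deep term. Let $\alpha_1$ be the vector attached to a largest one, and let $\fn_1\in\cN(X)$ be its level. A term whose vector is $a\alpha_1$, with $a\in F^\times$, has level $a^2\fn_1$. As levels are squarefree, this level is $\fn_1$. All these terms together therefore contribute at most $\lambda_w(T_{\fn_1}x)\ll X\log X$, by Proposition~\ref{prop:global}.

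We may thus assume that there are further deep terms. Let $D$ be the largest of them and $\alpha_2$ its vector. By Lemma~\ref{lem:plane}(1), all their vectors lie in
\[ \Pi=\Lambda\cap(F\alpha_1+F\alpha_2). \]
Let $\mu_1\leq\dots\leq\mu_{2d}$ be the successive minima of $\Pi$, and put $m_1=\mu_1^{2d}$ and $m_2=\mu_{d+1}^{2d}$. Among any $d+1$ vectors independent over $\Q$, two are independent over $F$. Multiplying those two by an integral basis of $O_F$ shows that $\mu_{2d}\ll\mu_{d+1}$. The same argument applied to $\alpha_1,\alpha_2$ shows that $1\leq m_1\leq m_2\ll X$. Hence $\Pi$ has $O(X/\sqrt{m_1m_2})$ vectors of size $O(X)$, and
\begin{equation}\label{eq:J}
J_w(X)\ll X\log X+\frac{XD}{\sqrt{m_1m_2}}.
\end{equation}

Now let $\alpha\in\Pi$ be any admissible vector of size $O(X)$. By Lemma~\ref{lem:plane}(2) and Proposition~\ref{prop:lattice}(iii), there is $g\in\Delta$ with
\begin{equation}\label{eq:D}
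\deg g\leq\size(\alpha),\qquad D\leq\lambda_w(T_gx)+O(\log X).
\end{equation}
We claim that $\Pi$ contains an admissible vector of size $O(m_2)$. Take a $\ZZ$-basis of $\Pi$ consisting of vectors of size $O(m_2)$.
\begin{itemize}
\item If $w$ is infinite, any basis vector is admissible.
\item If $w$ is good, then $Q$ is non-zero modulo $\fp$ on $\Pi$, since $\alpha_1$ is admissible. So it is non-zero modulo $\fp$ on a basis vector or on a sum of two.
\item If $w$ is finite and bad, reduce the coordinates of $\alpha_1$ modulo $m_w$.
\end{itemize}
This proves the claim. Together with \eqref{eq:D}, \eqref{eq:upper} and \eqref{eq:rho}, it gives $D\ll m_2\log X\log\log X$. Substituting in \eqref{eq:J} and using $m_2\ll X$, we get
\begin{equation}\label{eq:J2}
J_w(X)\ll X\log X+\frac{X^{3/2}\log X\log\log X}{m_1^{1/2}}.
\end{equation}
The first assertion follows.

Finally let $w$ be good, and let $e$ be a shortest non-zero vector of $\Pi$, so that $\size(e)=m_1$. If $e$ is admissible, apply \eqref{eq:D} with $\alpha=e$ and call the resulting element $g_w$. Since $\sqrt{m_1m_2}\geq m_1\geq\deg g_w$, the bound \eqref{eq:J} gives (I). If $e$ is not admissible, then $Q(e)$ is a non-zero element of $\fp$. Hence $\Nm\fp\leq m_1\ll X$ by \eqref{eq:size}, and \eqref{eq:J2} gives (II).
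\end{proof}

\begin{corollary}\label{cor:fixed}
For each fixed place $w$ we have $I_w(X)=o(X^2\log X)$.
\end{corollary}

\begin{proof}
Given $\varepsilon>0$, take $D$ as in Lemma~\ref{lem:count}(2). For large $X$,
\[ I_w(X)\leq O(DX^2)+\varepsilon C_0X^2\log X+J_w(X), \]
and $J_w(X)\ll X^{3/2}(\log X)^2$.
\end{proof}

\section{Assembling the estimates}\label{sec:assembly}

We keep the standing assumptions that $y$ is not in the Hecke orbit of $x$ and that $\sum_{\fp\in P}1/\Nm\fp$ converges. Under them we have the following more precise form of the main result.

\begin{theorem}\label{thm:full}
For large $X$, let $W(X)$ be the set of good places $w$ with $I_w(X)>0$. Then $\#W(X)\gg X$. Every $w\in W(X)$ is exceptional and satisfies $\log\Nm w\ll X\log X$.
\end{theorem}

\begin{proof}
Let $w\in W(X)$ lie above the rational prime $p$. Then $\lambda_w(T_\fn x)>0$ for some $\fn\in\cN(X)$, so $w$ is exceptional and $\fp\nmid\fn$. By Theorem~\ref{thm:facts}(2), the points of $T_\fn x$ are defined over an unramified extension of $\Q_p$. Hence $\log p\leq\lambda_w(T_\fn x)\ll X\log X$, which proves the last assertion.

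Put $n=\#W(X)$. By \eqref{eq:lower} there is $c>0$ with $\sum_wI_w(X)\geq2cX^2\log X$. For good $w$, Lemma~\ref{lem:count}(1) gives a constant $C_1$ such that
\[ I_w(X)\leq C_1\Bigl(X+\frac{X^2}{\Nm\fp}\Bigr)\log X+J_w(X). \]
Choose a finite set $\Sigma$ of places, independent of $X$ and containing the bad ones, such that the sum of $C_1/\Nm\fp$ over the exceptional places outside $\Sigma$ is less than $c/2$. By Corollary~\ref{cor:fixed}, the places in $\Sigma$ contribute at most $(c/2)X^2\log X$ once $X$ is large. Therefore
\begin{equation}\label{eq:final}
cX^2\log X\leq C_1nX\log X+\sum_{w\in W(X)}J_w(X).
\end{equation}

We bound the last sum using Proposition~\ref{prop:deep}. The terms $X\log X$ there contribute $O(nX\log X)$ in all. Since $\sum_{\Nm\fp\ll X}\Nm\fp^{-1/2}\ll X^{1/2}/\log X$, the remaining terms of type (II) contribute $O(X^2\log\log X)$.

We group the places of type (I) according to the double coset $Ug_wU$. At most $n$ double cosets occur, all with $\deg g_w\ll X$. Apply \eqref{eq:upper} to each of them, and then use the Cauchy--Schwarz inequality and \eqref{eq:rho}:
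\[ \sum_{w\text{ of type (I)}}\frac{\lambda_w(T_{g_w}x)}{\deg g_w}\ll\log X\sum_{UgU\text{ occurring}}\varrho(g)\ll(nX)^{1/2}\log X. \]
Dividing \eqref{eq:final} by $X^2\log X$, we obtain
\[ 1\ll\frac nX+\Bigl(\frac nX\Bigr)^{1/2}+\frac{\log\log X}{\log X}. \]
Hence $n\gg X$ for large $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cases excluded by the standing assumptions were settled in Sections~\ref{sec:recap} and~\ref{sec:sparse}. In the remaining case take $X=c'\log t/\log\log t$, with $c'>0$ small. By Theorem~\ref{thm:full}, the set $W(X)$ is contained in $\Exc(x,y;t)$ and has $\gg X$ elements.
\end{proof}

\section{Families of abelian varieties}\label{sec:av}

It remains to pass from Hecke translates to isogenies. Let $B^\times_+$ be the group of elements of totally positive reduced norm, and $\cO^1$ the group of norm one units of $\cO$. Both act on the upper half-plane $\HH$.

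\begin{proposition}\label{prop:av}
Let $\cA\to C$ be an abelian scheme over a curve, defined over a number field $k\subset\C$. Suppose that $C(\C)=\Gamma\backslash\HH$, where $\Gamma$ is torsion-free and commensurable with the image of $\cO^1$. Suppose also that the fibres at $\zeta$ and $\beta\zeta$ are isogenous, for all $\zeta\in\HH$ and $\beta\in B_+^\times$. Then for any $s,s'\in C(k)$, the fibres $\cA_s$ and $\cA_{s'}$ have geometrically isogenous reductions at $\gg\log t/\log\log t$ primes of norm at most $t$.
\end{proposition}

\begin{proof}
We may enlarge $k$. Take $U$ as in Section~\ref{sec:recap}, and let $Y$ be the component of $M_U$ which is the image of $\HH\times\{1\}$. By commensurability, $C$ and $Y$ have a common finite \'etale cover $C'$, compatible with the uniformisations. Lift $s$ and $s'$ to points $x'$ and $y'$ of $C'$, and let $x$ and $y$ be their images in $Y$. Outside finitely many primes, the curves extend to smooth proper models, the covers remain \'etale, and $\cA$ extends to an abelian scheme.

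Let $w$ be an exceptional prime for $(x,y)$ outside this finite set. Choose a point $z$ in the Hecke orbit of $x$ with the same reduction as $y$. Then $z$ lies on $Y$, and it lifts to a point $z'$ of $C'$ with the same reduction as $y'$. Two points of $Y$ in one Hecke orbit have preimages in $\HH$ which differ by an element of $B_+^\times$. So $\cA_{z'}$ is isogenous to $\cA_s$, and its reduction is that of $\cA_{s'}$. Theorem~\ref{thm:main} now gives the result.
\end{proof}

\begin{example}[Unitary families]\label{ex:unitary}
Let $F\neq\Q$ and let $E/F$ be a CM quadratic extension. Let $W$ be a Hermitian plane over $E$ which has signature $(1,1)$ at one real place and is definite at the others. Its group of unitary similitudes is $(B^\times\times E^\times)/F^\times$, for a quaternion algebra $B$ as above. At fine level, a component of the associated moduli space of polarised abelian varieties with $E$-action is a curve $\Gamma\backslash\HH$, and the fibre at $\zeta$ has rational homology $W$. An element $\beta\in B_+^\times$ acts on $W$ and carries the Hodge structure at $\zeta$ to the one at $\beta\zeta$. So Proposition~\ref{prop:av} applies.
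\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
The Jacobian of $v^5=u(u-1)(u-a)$ has an action of $\ZZ[\zeta_5]$, with signatures $(1,1)$ and $(2,0)$ at the two real places of $\Q(\sqrt5)$; see \cite{dJN}. As the parameter space is connected, all these Jacobians occur as fibres over a single component of one of the moduli spaces of Example~\ref{ex:unitary}. This proves (1).

In Mumford's construction \cite{Mum}, the field $F$ is cubic and the corestriction of $B$ to $\Q$ is $M_8(\Q)$. The group $B^\times$ acts on the rational homology $\Q^8$ through the resulting norm map, and $B_+^\times$ permutes the Hodge structures of the family according to its action on $\HH$. So Proposition~\ref{prop:av} applies, and proves (2).
\end{proof}

\end{document}
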